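\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}

\begin{document}
\allowdisplaybreaks

\title[Rigidity for the critical Lane--Emden system]{Rigidity for the Critical Lane--Emden System under Nonnegative Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete manifold with nonnegative Ricci curvature which carries a positive solution of the critical Lane--Emden system is Euclidean, and that the solution is a ground state. This holds on the whole critical hyperbola, in every dimension $n\ge3$, with no assumption on energy, decay, boundedness or volume growth. It extends to all monotone nonlinearities satisfying the non-strict Pohozaev condition. The role of Obata's identity is played by a sharp inequality for pairs of level sets, which follows from a gradient Harnack estimate for Green potentials.
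\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a complete connected Riemannian manifold of dimension $n\ge3$ without boundary. For the Lane--Emden system
\begin{equation}\label{eq:LE}
-\Delta u=v^p,\qquad -\Delta v=u^q\qquad\text{in }M,
\end{equation}
with $p,q>0$, the Sobolev exponent is replaced by the critical hyperbola
\begin{equation}\label{eq:hyperbola}
\frac1{p+1}+\frac1{q+1}=\frac{n-2}n.
\end{equation}
On $\R^n$ there is no positive solution below the hyperbola. This is the Lane--Emden conjecture, proved for $n=3,4$ in \cite{SZ,PQS,Souplet} and for all $n$ in a recent preprint of OpenAI \cite{OpenAI}. On the hyperbola there is a positive radial ground state $(U_0,V_0)$ with $U_0(0)=1$ \cite{Lions,HV}. Guo, Hu, Peng and Yuan \cite{GHPY} recently showed that every positive solution on $\R^n$ then has the form
\begin{equation}\label{eq:bubble}
u(x)=\lambda^{\frac n{q+1}}U_0(\lambda|x-x_0|),\qquad
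v(x)=\lambda^{\frac n{p+1}}V_0(\lambda|x-x_0|).
\end{equation}

For a single equation, the corresponding results are theorems about Ricci curvature, and go back to the identities of Obata \cite{Obata} and Gidas--Spruck \cite{GS}. In particular, a manifold with $\Ric\ge0$ on which $-\Delta u=u^{(n+2)/(n-2)}$ has a positive solution is Euclidean. This was proved under additional hypotheses or in low dimensions in \cite{FMM,CatMon,CFP}, and very recently in general by He, Sun and Wang \cite{HSW}. Obata's method also applies in the biharmonic case $q=1$; see V\'etois \cite{Vetois}, Ma--Wu--Wu \cite{MWW} and Li--Wu--Zhou \cite{LWZ}. There it needs a pointwise estimate, the positivity of a scalar curvature. Lee, Li and Wei \cite{LLW} found the analogue of this estimate on $\R^n$ for a range of exponents $q>1$, in the form $|\nabla v|^2<C\,u^qv$ with a sharp constant.

The present paper proves the rigidity theorem to which these works point. For general $(p,q)$ the system is not conformally invariant, the ground state is not explicit, and the term $\Ric(\nabla u,\nabla v)$ in Bochner's formula has no sign. Nevertheless, the following holds.

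\begin{theorem}\label{thm:main}
Suppose that $\Ric\ge0$ and that $p,q>0$ satisfy \eqref{eq:hyperbola}. If \eqref{eq:LE} has a positive classical solution $(u,v)$, then $M$ is isometric to $\R^n$, and $(u,v)$ is given by \eqref{eq:bubble} for some $\lambda>0$ and $x_0\in\R^n$.
\end{theorem}

Theorem~\ref{thm:main} contains the classification in \cite{GHPY} and the semilinear case of the rigidity theorem in \cite{HSW}, and its proof uses neither. Apart from the cases $p=q$ and $\min\{p,q\}=1$, we know of no earlier rigidity theorem of this kind, even for solutions of finite energy. The proof needs only the sign condition from the Pohozaev identity, and we give it in that generality.

\begin{theorem}\label{thm:general}
Let $M,p,q$ be as in Theorem~\ref{thm:main}. Let $\varphi,\psi$ be continuous and nondecreasing on $[0,\infty)$ and positive on $(0,\infty)$. Put $\Phi(s)=\int_0^s\varphi$, $\Psi(s)=\int_0^s\psi$, and assume that
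\begin{equation}\label{eq:sign}
s\varphi(s)\le(q+1)\Phi(s),\qquad s\psi(s)\le(p+1)\Psi(s)\qquad\text{for all }s>0.
\end{equation}
If $u,v\in C^2(M)$ are positive and
\begin{equation}\label{eq:general}
-\Delta u=\psi(v),\qquad-\Delta v=\varphi(u)\qquad\text{in }M,
\end{equation}
then $M$ is isometric to $\R^n$, $\varphi(u)=c_1u^q$ and $\psi(v)=c_2v^p$ for some constants $c_1,c_2>0$, and suitable constant multiples of $u$ and $v$ are given by \eqref{eq:bubble}.
\end{theorem}

On $\R^n$, Hu, Long and Zou \cite{HLZ} proved nonexistence when \eqref{eq:sign} holds for a pair strictly below the hyperbola, under a further superlinearity condition; see also \cite{QS}. Theorem~\ref{thm:general} reaches the endpoint and identifies the case of equality. The hypothesis on the Ricci curvature cannot be weakened to one on the scalar curvature (Remark~\ref{rem:sharp}).

Instead of applying a gradient estimate to $v$ itself, we write $v$ as a superposition of the Green potentials $w$ of the superlevel sets of $-\Delta v$, and use the sharp bound $|\nabla w|^2\le\frac{n-2}nw$ for each of them. In $\R^n$ this bound is due to Tkachev \cite{Tkachev}. We prove it under $\Ric\ge0$ by a two-point maximum principle in the spirit of \cite{AC}. Together with Weinberger's $P$-function \cite{Weinberger}, it assigns a nonnegative deficit to every pair of open sets. The idea of pairing the superlevel sets of the two sources comes from \cite{OpenAI}, and that of keeping the remainder as a measure of asymmetry comes from \cite{GHPY}. Both papers slice the sets along Euclidean lines; here torsion functions take the place of the slices. To treat infinite energy, we cut $M$ along a boundary which avoids the concentration points of the solution at every scale. This shows that the total deficit is finite. It is then bounded by the Pohozaev invariant of a singular radial solution, which is never positive.

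In Section~\ref{sec:basic} we prove the gradient Harnack estimate and three auxiliary lemmas. Section~\ref{sec:ineq} begins with a motivating example, and then establishes the inequality for two sets and its localization. The theorems are proved in Section~\ref{sec:main}.

\section{Some basic estimates}\label{sec:basic}

From now on the hypotheses of Theorem~\ref{thm:general} are in force. Set
\[
f=\varphi(u),\qquad g=\psi(v),\qquad \kappa=\frac{n-2}n,\qquad
\alpha=\frac n{q+1},\qquad\beta=\frac n{p+1}.
\]
Then $\alpha+\beta=n-2$, $q\alpha=\beta+2$, $p\beta=\alpha+2$ and $pq>1$. Fix $o\in M$ and write $B_R=B_R(o)$. We denote by $|A|$ the volume of a set $A$, by $N_t(A)$ its open $t$-neighborhood, and by $(h)_A$ the mean of $h$ over $A$. Until Section~\ref{sec:main}, the constants $c,C>0$ depend only on $n,p,q$ and on any parameters shown as subscripts.

Since $u$ is a nonconstant positive superharmonic function, $M$ is noncompact and has a minimal positive Green function $G$. We write $Gh=\int G(\cdot,y)h(y)\,dy$. Besides the Bishop--Gromov and Laplacian comparison theorems, we use the estimate of Li and Yau \cite{LY},
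\begin{equation}\label{eq:LY}
c\,\Gamma(x,d(x,y))\le G(x,y)\le C\,\Gamma(x,d(x,y)),\qquad
\Gamma(x,r):=\int_r^\infty\frac{t\,dt}{|B_t(x)|},
\end{equation}
and that of Cheng and Yau \cite{CY}: if $h\ge0$ is harmonic in $B_{2r}(x)$, then
\begin{equation}\label{eq:CY}
|\nabla h|\le Ch/r\qquad\text{in }B_r(x).
\end{equation}

\begin{lemma}[Gradient Harnack estimate]\label{lem:harnack}
Let $0\le\rho\le1$ and suppose that $w=G\rho$ is finite. Then, for $x,y\in M$ and $z>1$,
\begin{equation}\label{eq:harnack}
w(y)\le z^{\frac{n-2}2}w(x)+\frac{d(x,y)^2}{2n(z-1)}.
\end{equation}
Consequently $|\nabla w|^2\le\kappa w$, and $\sqrt w$ is $\frac12$-Lipschitz.
\end{lemma}

\begin{proof}
By approximation it suffices to prove \eqref{eq:harnack} for $\rho\in C_c^\infty(M)$. Then $w$ is smooth and tends to $0$ at infinity. Let $\nu=(n-2)/2$, $\lambda>1/(2n)$ and $\tilde w=w+\eps$ with $\eps>0$. Suppose that
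\[
\Theta(x,y,z):=\tilde w(y)-z^\nu\tilde w(x)-\lambda\frac{d(x,y)^2}{z-1}
\]
is positive somewhere. Since $\Theta\le w(y)-w(x)-\eps(z^\nu-1)-\lambda d^2/(z-1)$, it attains its maximum on $M\times M\times(1,\infty)$, at a point with $d=d(x,y)>0$. Let $\gamma:[0,1]\to M$ be a minimizing geodesic from $y$ to $x$. Let $e_1,\dots,e_n$ be a parallel orthonormal frame along it with $e_n=\gamma'/d$, and put $s=d/(z-1)$. Varying $z$, and moving $x$ along $\gamma$, gives
\begin{equation}\label{eq:first}
\nu z^{\nu-1}\tilde w(x)=\lambda s^2,\qquad z^\nu w_n(x)=-2\lambda s.
\end{equation}

For $i<n$, consider the curves $\xi\mapsto\exp_{\gamma(\xi)}\bigl(t(1+(z-1)\xi)e_i\bigr)$. Their energies bound the squared distances between their endpoints. Since $\Ric\ge0$, the second variations of these energies add up to at most $2(n-1)(z-1)^2$. Hence
\[
\sum_{i<n}\bigl(w_{ii}(y)-z^{\nu+2}w_{ii}(x)\bigr)\le2\lambda(n-1)(z-1).
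\]
Next let $y_t$ and $x_t$ move toward each other along $\gamma$ with speeds $1$ and $z$, and let $z_t=z-2zt/s$. Then $d(x_t,y_t)\le d-(1+z)t$ for small $|t|$. At $t=0$, using \eqref{eq:first},
\begin{align*}
\partial_t^2\,\frac{(d-(1+z)t)^2}{z_t-1}&=\frac{2\,(2z-(1+z))^2}{z-1}=2(z-1),\\
\partial_t^2\bigl(z_t^\nu\tilde w(x_t)\bigr)&=z^{\nu+2}w_{nn}(x)-8\nu\lambda z+4(\nu-1)\lambda z
=z^{\nu+2}w_{nn}(x)-2n\lambda z.
\end{align*}
Thus $w_{nn}(y)-z^{\nu+2}w_{nn}(x)\le2\lambda(z-1)-2n\lambda z$. Adding the two inequalities, we get
\[
-1\le\Delta w(y)-z^{\nu+2}\Delta w(x)\le-2n\lambda<-1,
\]
which is absurd. Letting $\eps\to0$ and $\lambda\to1/(2n)$ proves \eqref{eq:harnack}.

For general $\rho$ we have $w\in C^1$. Taking $z=1+k\,d(x,y)$ and letting $y\to x$ gives $|\nabla w|\le\nu kw+1/(2nk)$. It remains to minimize over $k>0$.
\end{proof}

The size of the solution at scale $r\ge0$ is measured by the truncated potentials
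\[
u_r(x):=\int_r^\infty t\,(g)_{B_t(x)}\,dt=\int_M\Gamma\bigl(x,\max\{r,d(x,y)\}\bigr)g(y)\,dy,
\qquad v_r(x):=\int_r^\infty t\,(f)_{B_t(x)}\,dt.
\]
We also put $L_rh(x)=\int_0^rt\,(h)_{B_t(x)}\,dt$. By Fubini's theorem and volume doubling,
\begin{equation}\label{eq:fubini}
\int_AL_rh\le Cr^2\int_{N_r(A)}h\qquad\text{for }h\ge0.
\end{equation}

\begin{lemma}\label{lem:potential}
We have $u=Gg$ and $cu\le u_0\le Cu$. Moreover,
\begin{gather}
u_r(x)\le C(R/r)^{n-2}u_R(x')\qquad\text{if }0<r\le R,\ d(x,x')\le4R,\label{eq:compare}\\
r^2(g)_{B_r(x)}+(u)_{B_r(x)}\le Cu_r(x)\le C\inf_{B_r(x)}u.\label{eq:mean}
\end{gather}
The same holds for $v$ and $f$. Finally, with a constant $C_*$ depending on the solution,
\begin{equation}\label{eq:decay}
u_R(o)\le C_*R^{-\alpha},\qquad v_R(o)\le C_*R^{-\beta}\qquad\text{for all }R>0.
\end{equation}
\end{lemma}

\begin{proof}
By the Riesz decomposition and \eqref{eq:CY}, $u-Gg$ and $v-Gf$ are nonnegative constants. If the first were positive, then $\inf f>0$, and \eqref{eq:LY} would give $Gf=\infty$. Hence $u=Gg$, and likewise $v=Gf$. The comparison with $u_0$ is \eqref{eq:LY}.

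With $k=5R/r$, we have $(g)_{B_t(x)}\le(2k)^n(g)_{B_{kt}(x')}$ for $t\ge r$, which gives \eqref{eq:compare}. The last inequality in \eqref{eq:mean} follows from \eqref{eq:compare} and $u_r\le Cu$. The first follows from volume doubling, the identity $u_0=u_r+L_rg$, and \eqref{eq:fubini}.

By \eqref{eq:sign}, $\Phi(s)/s^{q+1}$ is nonincreasing. Hence $\varphi(s)\ge\Phi(s)/s$ is at least a positive multiple of $s^q$ on bounded intervals, and similarly for $\psi$. By \eqref{eq:mean},
\begin{equation}\label{eq:nonlinear}
\varphi(cu_r(x))\le Cr^{-2}v_r(x),\qquad\psi(cv_r(x))\le Cr^{-2}u_r(x).
\end{equation}
Since $u_R(o)$ and $v_R(o)$ are bounded, the numbers $a=R^\alpha u_R(o)$ and $b=R^\beta v_R(o)$ satisfy $a^q\le C_*b$ and $b^p\le C_*a$. As $pq>1$, this proves \eqref{eq:decay}.
\end{proof}

The next lemma carries integral bounds outward along geodesics.

\begin{lemma}\label{lem:ray}
Let $0<\eps<L$ and $r=d(o,\cdot)$. Let $h,h_1,h_2\ge0$, and suppose that along almost every minimizing geodesic from $o$ in $B_L$ the function $h$ is locally absolutely continuous, with $\partial_rh\le h_1-h_2$. Then
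\[
\int_{B_L\setminus B_\eps}(h+h_2)\le C_L\,\eps^{-n}\int_{B_\eps}h+C_{L,\eps}\int_{B_L}h_1 .
\]
\end{lemma}

\begin{proof}
In polar coordinates the volume element is $r^{n-1}A(r,\xi)\,dr\,d\xi$, where $A$ is nonincreasing in $r$ and vanishes beyond the cut locus. Therefore
\[
(hA)(r,\xi)+\int_s^rh_2A\le(hA)(s,\xi)+\int_s^rh_1A\qquad\text{for }\eps/2<s<\eps<r<L.
\]
Average in $s$ and integrate in $\xi$. Integrating in $r$ gives the bound for $h$, and letting $r\to L$ gives the bound for $h_2$.
\end{proof}

We close this section by determining the sign of the Pohozaev invariant \cite{Mitidieri} of a singular radial solution. For a function $h$ on $(0,\infty)$, let
\[
G_0h(r)=\frac1{n-2}\Bigl(r^{2-n}\int_0^rs^{n-1}h(s)\,ds+\int_r^\infty s\,h(s)\,ds\Bigr)
\]
be its Euclidean Newton potential.

\begin{lemma}\label{lem:ode}
Suppose that $U=G_0(V^p)$ and $V=G_0(U^q)$, and that $r^\alpha U$ and $r^\beta V$ lie between two positive constants. Then
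\[
P:=r^n\Bigl(U'V'+\frac{U^{q+1}}{q+1}+\frac{V^{p+1}}{p+1}\Bigr)+r^{n-1}(\alpha UV'+\beta VU')
\]
is a nonpositive constant.
\end{lemma}

\begin{proof}
Differentiation shows that $P$ is constant. Put
\[
a=-\frac{rU'}U,\qquad b=-\frac{rV'}V,\qquad X=\frac{r^2V^p}U,\qquad Y=\frac{r^2U^q}V .
\]
Then $X,Y$ stay in a compact subset of $(0,\infty)$, and by the formula for $G_0$, $a,b$ stay in a compact subset of $(0,n-2)$. In the variable $t=\log r$,
\[
\dot a=X-a(n-2-a),\qquad\dot b=Y-b(n-2-b),\qquad\dot Y/Y=(b-\beta)-q(a-\alpha).
\]
Let $\langle\cdot\rangle$ be the limit of the means over $[0,t_k]$, where $t_k\to\infty$ is chosen so that all the means below converge. The derivative of a bounded function has mean zero. Hence $\langle a\rangle=\alpha$ and $\langle b\rangle=\beta$. Set
\[
A=\langle(a-\alpha)^2\rangle^{1/2},\qquad B=\langle(b-\beta)^2\rangle^{1/2},\qquad\chi=\langle(a-\alpha)(b-\beta)\rangle\le AB .
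\]
Then $\langle X\rangle=\alpha\beta-A^2\ge0$ and $\langle Y\rangle=\alpha\beta-B^2$. By symmetry we may assume $B\le A$. Integration by parts gives
\[
B^2-q\chi=-\langle\dot b\log Y\rangle=-\Bigl\langle\dot b\,\log\frac Y{b(n-2-b)}\Bigr\rangle\le0,
\]
so $B\le qA$ as well. Since $P/(r^{n-2}UV)=ab-\alpha b-\beta a+(\alpha Y+\beta X)/n$ and $\alpha\beta\ge A^2$,
\[
\Bigl\langle\frac P{r^{n-2}UV}\Bigr\rangle=\chi-\frac{2\alpha\beta+\beta A^2+\alpha B^2}n
\le AB-\frac{qA^2+B^2}{q+1}=-\frac{(A-B)(qA-B)}{q+1}\le0 .
\]
As $r^{n-2}UV$ is bounded, $P\le0$.
\end{proof}

\section{Derivation of the integral inequality}\label{sec:ineq}

For a measurable set $E$, let $w_E=G\one_E$. For an open set $E$, let $\zeta_E$ be the exit time from $E$ of the diffusion $X_t$ generated by $\Delta$. The torsion function of $E$ is $\tau_E(x)=\mathbb E_x\zeta_E$ in $E$, extended by zero. If $E$ is bounded, it is the solution of $-\Delta\tau_E=1$ in $H^1_0(E)$. In general, $\tau_E$ is the increasing limit of the torsion functions of any exhaustion of $E$, and $\tau_E\le w_E$. If $w_E$ is finite, then $\tau_E\in H^1_{\rm loc}(M)$ by Caccioppoli's inequality. For bounded $E$, put $H_Eh(x)=\mathbb E_xh(X_{\zeta_E})$. Dynkin's formula and the symmetry of the Dirichlet Green function give
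\begin{equation}\label{eq:dynkin}
\int_Eg\,\tau_E=\int_E(u-H_Eu),\qquad\int_Ef\,\tau_E=\int_E(v-H_Ev).
\end{equation}
None of this requires any regularity of $\partial E$.

For $\sigma,\theta>0$, let
\[
E_\sigma=\{f>\sigma\},\qquad F_\theta=\{g>\theta\}.
\]
Note that $w_{E_\sigma}\le v/\sigma$ and $w_{F_\theta}\le u/\theta$. With $s(\sigma)=\inf\{s\ge0:\varphi(s)>\sigma\}$, we have
\begin{equation}\label{eq:layer}
E_\sigma=\{u>s(\sigma)\},\qquad\int_0^\infty(t-s(\sigma))_+\,d\sigma=\Phi(t).
\end{equation}

\subsection{A motivating example}

Define the deficit of two bounded open sets by
\[
D(E,F):=\kappa\int_Ew_F-\int_F\tau_E-\int_E\tau_F .
\]
It vanishes for concentric Euclidean balls $E\subset F$. Indeed, if $E=\{|x|<a\}$, then $\kappa w_F-\tau_E-\tau_F=((n+2)|x|^2-na^2)/(2n^2)$ in $E$, and this has mean zero.

Suppose for a moment that $u,v\to0$ at infinity and that $\int fu=\int gv$ is finite. Then \eqref{eq:dynkin}, \eqref{eq:layer} and \eqref{eq:sign} give
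\[
\int_0^\infty\!\!\int_0^\infty D(E_\sigma,F_\theta)\,d\sigma\,d\theta=\kappa\int_Mfu-\int_M\Phi(u)-\int_M\Psi(v)\le0 .
\]
We show next that $D\ge0$, so that in this case almost all the deficits vanish. The rest of the section localizes this computation.

\subsection{The inequality for two sets}

\begin{lemma}\label{lem:delta}
Let $W$ be an open set with $w_W$ finite, and put $\delta_W:=\kappa w_W-|\nabla w_W|^2-\tau_W$. Then
\begin{equation}\label{eq:bochner}
\delta_W\ge0,\qquad-\Delta\delta_W\ge2\Bigl|\nabla^2w_W+\frac1nI\Bigr|^2\qquad\text{in }W.
\end{equation}
Moreover, there is $C_0=C_0(n)$ such that, for $x\in W$,
\begin{equation}\label{eq:far}
\delta_W(x)\ge c\int_{\{y\in W:\ d(x,y)^2\ge C_0w_W(x)\}}G(x,y)\,dy .
\end{equation}
\end{lemma}

\begin{proof}
Write $w=w_W$ and $h=\kappa w-|\nabla w|^2$. Then $h\ge0$ by Lemma~\ref{lem:harnack}, and Bochner's formula gives
\[
-\Delta h\ge\kappa+2|\nabla^2w|^2=1+2\bigl|\nabla^2w+\tfrac1nI\bigr|^2\qquad\text{in }W.
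\]
Thus $h\ge\tau_{W'}$ for every smooth open $W'\Subset W$, and \eqref{eq:bochner} follows.

Fix $x\in W$ and let $r^2=4n\,w(x)$. By Lemma~\ref{lem:harnack}, $w\le r^2$ in $B_r(x)$. For $K>2$, split $w=w_1+w_2$ with $w_2=w_{W\setminus B_{Kr}(x)}$. In $B_r(x)$ we have $|\nabla w_i|^2\le\kappa w_i\le r^2$ for $i=1,2$, and $|\nabla w_2|\le Cw_2/(Kr)$ by \eqref{eq:CY}. If $K=K(n)$ is large, then
\[
h\ge\kappa w_2-3r|\nabla w_2|\ge m:=c\,w_2(x)\qquad\text{in }B_r(x).
\]
For $W'\ni x$ as above, the function
\[
h-\tau_{W'}+\frac m{r^2}\bigl(d(x,\cdot)^2+2n\tau_{W'}\bigr)
\]
is superharmonic in $W'\cap B_r(x)$ by Laplacian comparison, and is at least $m$ on the boundary. Evaluate it at $x$ and use $2n\tau_{W'}(x)\le r^2/2$. Letting $W'\uparrow W$ gives $\delta_W(x)\ge m/2$. This is \eqref{eq:far} with $C_0=4nK^2$.
\end{proof}

For open sets $E,F$ with finite potentials, write $W=E\cup F$ and $Z=E\cap F$, and set
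\[
D_0(E,F):=\int_Z\bigl(\delta_W+|\nabla w_W-\nabla\tau_Z|^2\bigr)\ge0 .
\]

\begin{proposition}[Obata-type inequality]\label{prop:two}
For bounded open sets $E$ and $F$,
\[
D(E,F)\ge D_0(E,F)+\kappa\int_{E\setminus F}w_{F\setminus E}.
\]
\end{proposition}

\begin{proof}
By the symmetry of $G$, we have $\int_Ew_F=\int_Zw_W+\int_{E\setminus F}w_{F\setminus E}$. Since $\zeta_Z=\min\{\zeta_E,\zeta_F\}$ and $\zeta_W\ge\max\{\zeta_E,\zeta_F\}$,
\[
\int_F\tau_E+\int_E\tau_F=\int_Z(\tau_E+\tau_F)\le\int_Z(\tau_W+\tau_Z).
\]
Finally, $\int_Z\langle\nabla w_W,\nabla\tau_Z\rangle=\int_Z|\nabla\tau_Z|^2=\int_Z\tau_Z$. Hence $D_0(E,F)=\int_Z(\kappa w_W-\tau_W-\tau_Z)$, and the result follows.
\end{proof}

\subsection{The localized deficit}

By \eqref{eq:sign}, the function
\[
e:=\Phi(u)-\frac{uf}{q+1}+\Psi(v)-\frac{vg}{p+1}
\]
is nonnegative. For a bounded open set $\Omega$, define
\begin{align*}
\D(\Omega)&:=\int_\Omega e+\int_0^\infty\!\!\int_0^\infty D(E_\sigma\cap\Omega,F_\theta\cap\Omega)\,d\sigma\,d\theta,\\
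\D_\infty&:=\int_Me+\int_0^\infty\!\!\int_0^\infty D_0(E_\sigma,F_\theta)\,d\sigma\,d\theta .
\end{align*}
Our goal is to prove that $\D_\infty=0$. Suppose that $\Omega_j\supset B_{R_j}$ with $R_j\to\infty$. If $W$ is open with $w_W$ finite, then $w_{W\cap\Omega_j}\to w_W$ and $\tau_{W\cap\Omega_j}\to\tau_W$ in $C^1_{\rm loc}(W)$. Proposition~\ref{prop:two} and Fatou's lemma therefore give
\begin{equation}\label{eq:fatou}
\D_\infty\le\liminf_{j\to\infty}\D(\Omega_j).
\end{equation}

The deficit also controls the interaction between the concentrated parts of $f$ and $g$. Given $\Lambda>0$, put
\[
f^{[r]}=(f-\Lambda r^{-2}v_r)_+,\qquad g^{[r]}=(g-\Lambda r^{-2}u_r)_+ .
\]
These functions are nondecreasing in $r$. Define a measure on $M\times M$ by
\[
d\mu=G(x,y)\,f^{[d(x,y)]}(x)\,g^{[d(x,y)]}(y)\,dx\,dy .
\]

\begin{lemma}\label{lem:lower}
If $\Lambda=\Lambda(n)$ is large enough, then $\mu(\Omega\times\Omega)\le C\D(\Omega)$.
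\end{lemma}

\begin{proof}
Let $E=E_\sigma\cap\Omega$ and $F=F_\theta\cap\Omega$. If $(x,y)\in E\times F$, then $x\in Z$, or $y\in Z$, or $(x,y)\in(E\setminus F)\times(F\setminus E)$. By Proposition~\ref{prop:two} and \eqref{eq:far}, $CD(E,F)$ is therefore at least the integral of $G$ over the pairs in $E\times F$ with
\begin{equation}\label{eq:separated}
d(x,y)^2\ge C_0\max\{w_W(x),w_W(y)\}.
\end{equation}
Now fix $x\ne y$ in $\Omega$, let $d=d(x,y)$, and suppose that
\[
\Lambda d^{-2}v_d(x)<\sigma<f(x),\qquad\Lambda d^{-2}u_d(y)<\theta<g(y).
\]
Since $w_W\le v/\sigma+u/\theta$, Lemma~\ref{lem:potential} bounds the means of $w_W$ over $B_{\eps d}(x)$ and $B_{\eps d}(y)$ by $C\eps^{2-n}d^2/\Lambda$ for $0<\eps<1$. By Lemma~\ref{lem:harnack}, $\sqrt{w_W}\le\eps d+C(\eps^{2-n}/\Lambda)^{1/2}d$ at $x$ and at $y$. Choosing first $\eps$ and then $\Lambda$, we obtain \eqref{eq:separated}. Integration in $\sigma$ and $\theta$ completes the proof.
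\end{proof}

We fix this $\Lambda$. In the opposite direction, $\D(\Omega)$ is bounded by boundary terms. Below, $\ell(y)=d(y,\partial\Omega)$, and $u_\ell$ denotes the function $y\mapsto u_{\ell(y)}(y)$.

\begin{lemma}\label{lem:upper}
Let $S\subset M$ be measurable, and let $a=\sup_{\partial\Omega}G(g\one_{M\setminus S})$ and $b=\sup_{\partial\Omega}G(f\one_{M\setminus S})$. Then
\begin{multline}\label{eq:upper}
\D(\Omega)+\frac1{q+1}\int_{M\setminus\Omega}g\,G(f\one_\Omega)+\frac1{p+1}\int_{M\setminus\Omega}f\,G(g\one_\Omega)\\
\le\bigl(\Phi(a)+\Psi(b)\bigr)|\Omega|+C\int_S(gv_\ell+fu_\ell).
\end{multline}
\end{lemma}

\begin{proof}
Let $E=E_\sigma\cap\Omega$ and $s=s(\sigma)$. When the diffusion leaves $E$, either $u=s$ or $\zeta_E=\zeta_\Omega$. Since $u\le a+G(g\one_S)$ on $\partial\Omega$,
\[
H_Eu\le s+(a-s)_++H_\Omega G(g\one_S)\qquad\text{in }E.
\]
By \eqref{eq:dynkin} and \eqref{eq:layer},
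\[
\int_0^\infty\!\!\int_Mg\,\tau_{E_\sigma\cap\Omega}\,d\sigma\ge\int_\Omega\Phi(u)-\Phi(a)|\Omega|-\int_\Omega f\,H_\Omega G(g\one_S).
\]
As $G(\cdot,y)$ is superharmonic,
\[
H_\Omega[G(\cdot,y)](x)\le\min\Bigl\{G(x,y),\ \sup_{\partial\Omega}G(\cdot,y)\Bigr\}\le C\,\Gamma\bigl(y,\max\{d(x,y),\ell(y)\}\bigr).
\]
Hence $\int_\Omega f\,H_\Omega G(g\one_S)\le C\int_Sgv_\ell$. The same argument applies to $F_\theta$. With $\mathcal E=\int_\Omega f\,G(g\one_\Omega)$, it follows that the right side of \eqref{eq:upper} is at least
\[
\D(\Omega)-\kappa\mathcal E+\frac1{q+1}\int_\Omega fu+\frac1{p+1}\int_\Omega gv .
\]
Now $\int_\Omega fu=\mathcal E+\int_{M\setminus\Omega}g\,G(f\one_\Omega)$, and similarly for $\int_\Omega gv$. By \eqref{eq:hyperbola}, the terms containing $\mathcal E$ cancel.
\end{proof}

\subsection{Choice of the domain}

The last term in \eqref{eq:upper} is large when $\partial\Omega$ passes through points where the solution concentrates. At each scale, such a point is either isolated, so that $\partial\Omega$ can be moved away from it, or it has neighbors, so that its contribution is controlled by $\mu$.

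\begin{lemma}\label{lem:domain}
Let $x_0\in M$, $0<T<R$ and $S=\{|d(x_0,\cdot)-R|<T\}$. There is an open set $\Omega$ with $B_R(x_0)\subset\Omega\subset B_{R+T/2}(x_0)$ and
\[
\int_S(gv_\ell+fu_\ell)\le C\int_S(gv_T+fu_T)+C\mu(S\times S).
\]
\end{lemma}

\begin{proof}
Let $K$ be a large integer, to be fixed below, and put $T_k=(40K)^{-k}T$ and $\rho_k=T_k/20$. Starting from $\Omega_0=B_R(x_0)$, we construct open sets $\Omega_k$ such that, with
\[
S_k=N_{T_k}(\partial\Omega_k),\qquad m_k=\int_{S_k}(gv_{T_k}+fu_{T_k}),\qquad
\mu_k=\mu\bigl((S\times S)\cap\{\rho_k\le d<5\rho_k\}\bigr),
\]
we have
\begin{equation}\label{eq:induction}
\Omega_k\subset\Omega_{k+1}\subset N_{7\rho_k}(\Omega_k),\qquad S_{k+1}\subset N_{7\rho_k}(\partial\Omega_k),\qquad m_{k+1}\le\tfrac12m_k+C\mu_k .
\end{equation}
In particular $S\supset S_0\supset S_1\supset\cdots$.

Suppose that $\Omega_k$ is given, and write $\rho=\rho_k$. Call $y$ an \emph{$f$-peak} if
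\[
\int_{B_\rho(y)}f^{[\rho]}>\int_{B_{5\rho}(y)\setminus B_\rho(y)}f^{[\rho]},
\]
and define $g$-peaks in the same way. The distance between two $f$-peaks cannot lie in $[2\rho,4\rho]$, since each of the two balls would carry more mass than the other. So the $f$-peaks fall into classes: two points of one class are less than $2\rho$ apart, and points of different classes are more than $4\rho$ apart. The same holds for the $g$-peaks.

Consider a finite chain of peaks of either kind, with steps shorter than $\rho$. The points between two successive $f$-peaks of the chain are $g$-peaks of one class, so these two $f$-peaks are less than $4\rho$ apart. Thus all the $f$-peaks of the chain lie in one class, and so do all its $g$-peaks. The chain therefore has diameter less than $5\rho$.

Let $\Omega'$ be the union of $\Omega_k$ and all such chains starting in $N_\rho(\Omega_k)$. Then $\Omega'\subset N_{6\rho}(\Omega_k)$, and the set
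\[
Y=\{0<d(\cdot,\Omega')<\rho\}\subset N_{7\rho}(\partial\Omega_k)
\]
contains no peak. Note that $N_{5\rho}(Y)\subset S_k$.

Let $y\in Y$. We have $g\le g^{[\rho]}+\Lambda\rho^{-2}u_\rho$ at $y$, and $f\le f^{[\rho]}+C\rho^{-2}v_\rho(y)$ in $B_\rho(y)$ by \eqref{eq:compare}. Since $v_{T_{k+1}}(y)=v_\rho(y)+\int_{T_{k+1}}^\rho t\,(f)_{B_t(y)}\,dt$, it follows that, at $y$,
\begin{equation}\label{eq:split}
gv_{T_{k+1}}\le Cgv_\rho+C\rho^{-2}L_\rho(fu_\rho)+C_K\,\rho^2g^{[\rho]}\,(f^{[\rho]})_{B_\rho(y)} .
\end{equation}
By \eqref{eq:fubini} and \eqref{eq:compare}, the first two terms on the right have integral at most $Cm_k$ over $Y$, with $C$ independent of $K$. Next, $y$ is not an $f$-peak, and $G(x,y)\ge c\rho^2/|B_\rho(y)|$ when $d(x,y)<5\rho$. So the last term is at most
\[
C_K\,g^{[\rho]}(y)\int_{\{\rho\le d(x,y)<5\rho\}}G(x,y)f^{[\rho]}(x)\,dx,
\]
whose integral over $Y$ is at most $C_K\mu_k$. The term $fu_{T_{k+1}}$ is treated in the same way.

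The boundaries of the $K$ open sets $N_{(2i-1)T_{k+1}}(\Omega')$, $1\le i\le K$, have disjoint $T_{k+1}$-neighborhoods, all contained in $Y$. One of these sets, which we take as $\Omega_{k+1}$, therefore gives $m_{k+1}\le CK^{-1}m_k+C_K\mu_k$. Fixing $K$ large proves \eqref{eq:induction}.

The intervals $[\rho_k,5\rho_k)$ are disjoint, so $\sum_km_k\le2m_0+C\mu(S\times S)$. Since $u,v,f,g$ are continuous and positive on $\overline S$, we can choose $j$ so large that $u_0\le2u_{T_j}$ and $v_0\le2v_{T_j}$ in $S$. Let $\Omega=\Omega_j$. Then $\Omega\subset B_{R+T/2}(x_0)$, because $\sum_k7\rho_k<T/2$. For $k\le j$ we have $\partial\Omega\subset N_{T_k/2}(\partial\Omega_k)$, so $\ell\ge T_k/2$ outside $S_k$. By \eqref{eq:compare}, the integral of $gv_\ell+fu_\ell$ over $S_k\setminus S_{k+1}$ is at most $Cm_k$ for $k<j$, and its integral over $S\setminus S_0$ is at most $C\int_S(gv_T+fu_T)$. Its integral over $S_j$ is at most $2m_j$. Adding these bounds proves the lemma.
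\end{proof}

\subsection{The bounds used in the proof}

Set
\[
J(x,r):=r^{-2}|B_r(x)|\,u_r(x)\,v_r(x).
\]
By \eqref{eq:decay} and Bishop's inequality, $J(o,R)$ is bounded in $R$.

\begin{corollary}\label{cor:finite}
We have $\mu(M\times M)<\infty$ and $\D_\infty\le C\liminf_{R\to\infty}J(o,R)<\infty$.
\end{corollary}

\begin{proof}
Write $\mu(x,r)=\mu(B_r(x)\times B_r(x))$, which is finite. Divide $B_{2r}(x)\setminus B_r(x)$ into $m$ shells of half-width $T=r/(2m)$. One of them, $S$, satisfies $\mu(S\times S)\le\mu(x,2r)/m$. Let $\Omega$ be given by Lemma~\ref{lem:domain}.

The distance from $\partial\Omega$ to $M\setminus S$ is at least $T/2$. So in Lemma~\ref{lem:upper} we have $a\le C\sup_{\partial\Omega}u_{T/2}\le C_mu_r(x)$. Since $\Phi(s)/s^{q+1}$ is nonincreasing and $\Phi(s)\le s\varphi(s)$, \eqref{eq:nonlinear} gives $\Phi(a)|\Omega|\le C_mJ(x,r)$. The same bound holds for $\Psi(b)|\Omega|$ and, by Lemma~\ref{lem:potential}, for $\int_S(gv_T+fu_T)$. Hence
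\begin{equation}\label{eq:shell}
\D(\Omega)\le C_mJ(x,r)+C\mu(S\times S).
\end{equation}

Cover $B_{2r}(x)$ by at most $C$ balls $B_{r/8}(x_i)$ with $x_i\in B_{2r}(x)$. The pairs at distance at least $r/8$ contribute at most $C\int_{B_{2r}(x)}gv_{r/8}\le CJ(x,r)$ to $\mu(x,2r)$. Every other pair lies in one of the balls $B_{r/4}(x_i)$. By Lemma~\ref{lem:lower} and \eqref{eq:shell},
\[
\mu(x,r)\le C_mJ(x,r)+\frac Cm\sum_i\mu(x_i,r/4).
\]
We absorb the last term as in \cite{Simon}. Let $Q<\infty$ be the supremum of $(r/R)^{2n}\mu(x,r)$ over all $(x,r)$ with $d(o,x)+4r\le4R$. If $(x,r)$ is such a pair, so is $(x_i,r/4)$, and $J(x,r)\le C(R/r)^{2n}J(o,R)$ by \eqref{eq:compare}. Thus $Q\le C_mJ(o,R)+CQ/m$. Fixing $m$ large, we get $\mu(o,R)\le Q\le CJ(o,R)$, so $\mu$ is finite.

Finally, take $x=o$ and let $r\to\infty$ in \eqref{eq:shell}. Then $\mu(S\times S)\to0$, and \eqref{eq:fatou} gives the bound for $\D_\infty$.
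\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:general}}\label{sec:main}

Theorem~\ref{thm:main} is the case $\varphi(s)=s^q$, $\psi(s)=s^p$ of the following proof, in which no multiplication by constants is then needed.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We first prove that $\D_\infty=0$. By Corollary~\ref{cor:finite}, we may assume in Steps 1--4 that $\liminf_{R\to\infty}J(o,R)>0$. Constants may now depend on $M$ and on the solution.

\medskip
\noindent\textbf{Step 1:} The blow-down.

By \eqref{eq:decay} and Bishop's inequality, our assumption implies
\[
\omega:=\lim_{R\to\infty}\frac{n|B_R|}{R^n}>0,\qquad u_R(o)\ge cR^{-\alpha},\quad v_R(o)\ge cR^{-\beta}\quad\text{for }R\ge1 .
\]
In particular, $|B_t(x)|$ is comparable to $t^n$ and $G$ is comparable to $d^{2-n}$. By \eqref{eq:nonlinear}, $\varphi(s)\le Cs^q$ for small $s$. The monotone quotient $\Phi(s)/s^{q+1}$ thus has a finite positive limit at $0$. Since $\varphi$ is monotone, so does $\varphi(s)/s^q$. The same holds for $\psi(s)/s^p$. As $pq\ne1$, we may multiply $u$ and $v$ by constants so that the last two limits equal $1$. This preserves all our hypotheses.

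Let $R_j\to\infty$. Multiply the metric by $R_j^{-2}$, $u$ by $R_j^\alpha$ and $v$ by $R_j^\beta$. The rescaled nonlinearities satisfy \eqref{eq:sign} and converge locally uniformly to $s^q$ and $s^p$. The quantities $\D(\Omega)$, $\D_\infty$ and $\mu$ are unchanged. Until the end of Step~4 we work with the rescaled objects and omit the index $j$. We write $r=d(o,\cdot)$, and limits are taken as $j\to\infty$. For each $t>0$ and all large $j$, \eqref{eq:decay} holds and
\begin{equation}\label{eq:bounds}
\int_{B_t}f\le Ct^\alpha,\qquad\int_{B_t}g\le Ct^\beta,\qquad f\ge ct^{-\beta-2}\ \text{ and }\ g\ge ct^{-\alpha-2}\ \text{ in }B_t .
\end{equation}
Since $\mu$ is finite, $\mu(\{d\ge t\})\to0$ for each $t>0$. Since $\D_\infty$ is finite, $D_0(E_\sigma,F_\theta)\to0$ in $L^1_{\rm loc}(d\sigma\,d\theta)$. Passing to a subsequence,
\begin{equation}\label{eq:ae}
D_0(E_\sigma,F_\theta)\to0\qquad\text{for almost every }(\sigma,\theta).
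\end{equation}

We claim that there is a constant $C_1$ such that, for every $L$,
\begin{equation}\label{eq:uniform}
\int_{B_L}\bigl[(f-C_1r^{-\beta-2})_++(g-C_1r^{-\alpha-2})_+\bigr]\to0 .
\end{equation}
Let $0<2\eps<t<L$, $x\in B_\eps$, $y\in B_L\setminus B_t$ and $d=d(x,y)\ge r(y)/2$. By \eqref{eq:compare} and \eqref{eq:decay}, $g^{[d]}(y)\ge(g-C_1r^{-\alpha-2})_+(y)$. If $\eps$ is small in terms of $t$, then also $f^{[d]}(x)\ge1$, by \eqref{eq:bounds}. Since $\mu(\{d\ge t/2\})\to0$, the integral of $(g-C_1r^{-\alpha-2})_+$ over $B_L\setminus B_t$ tends to $0$. Its integral over $B_t$ is at most $Ct^\beta$. The argument for $f$ is the same, and \eqref{eq:uniform} follows.

\medskip
\noindent\textbf{Step 2:} The level sets are asymptotically balls centered at $o$.

Call $\sigma$ \emph{good} if the convergence in \eqref{eq:ae} holds for almost every $\theta$. Almost every $\sigma$ is good. We show that, for good $\sigma$ and every $L$,
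\begin{equation}\label{eq:round}
\inf_{a>0}\bigl|(E_\sigma\triangle B_a)\cap B_L\bigr|\to0 .
\end{equation}
Let $t=t(\sigma)=c\sigma^{-1/(\beta+2)}$, with $c$ so small that $B_{2t}\subset E_\sigma$ by \eqref{eq:bounds}. The mean of $w_{E_\sigma}\le v/\sigma$ over $B_t$ is at most $Ct^2$, so $w_{E_\sigma}\le Ct^2$ in $B_{2t}$ by Lemma~\ref{lem:harnack}. If $Z$ is open and $B_{2t}\subset Z\subset E_\sigma$, then $w_Z-\tau_Z\ge0$ is harmonic in $B_{2t}$. Lemma~\ref{lem:harnack} and \eqref{eq:CY} give
\begin{equation}\label{eq:torsion-gradient}
|\nabla\tau_Z|\le Ct\qquad\text{in }B_t,
\end{equation}
with $C$ independent of $\sigma$.

Fix a good $\sigma$ and $L>t$. Choose a good $\sigma'>\sigma$ with $\eps=t(\sigma')$ small, and then a large $L'>2L$. Choose $\theta$ so small that $B_{2L'}\subset F_\theta$, and such that \eqref{eq:ae} holds for both $(\sigma,\theta)$ and $(\sigma',\theta)$. Let $W=E_\sigma\cup F_\theta$ and $Z=E_\sigma\cap F_\theta$, and define $W'$ and $Z'$ in the same way with $\sigma'$.

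The function $w_W-w_{W'}$ is harmonic in $B_{2L'}$ and lies between $0$ and $w_{E_\sigma}$. If $L'$ is large, its gradient is at most $Ct^2/L'\le\eps$ in $B_\eps$. Together with \eqref{eq:ae} and \eqref{eq:torsion-gradient} for $\sigma'$, this gives
\[
(|\nabla w_W|)_{B_\eps}\le C\eps+o(1).
\]
If $L'$ is large, the Dirichlet Green function of $B_{L'}$ is at least $cL^{2-n}$ on $B_L\times B_L$. Hence, by \eqref{eq:bochner} and \eqref{eq:ae},
\[
\int_{B_L}\Bigl|\nabla^2w_W+\frac1nI\Bigr|^2\le C_L\inf_{B_t}\delta_W\to0 .
\]
Apply Lemma~\ref{lem:ray} with $h=|\nabla w_W+\frac rn\nabla r|$, $h_1=|\nabla^2w_W+\frac1nI|$ and $h_2=0$. We obtain $\int_{B_L}h\le C_L\eps+o(1)$. Using \eqref{eq:ae} once more,
\begin{equation}\label{eq:radial-torsion}
\int_{B_L}\Bigl|\nabla\tau_Z+\frac rn\one_Z\nabla r\Bigr|\le C_L\eps+o(1).
\end{equation}

Let $\bar\tau=(\tau_Z(o)-r^2/(2n))_+$, and let $B_a=\{\bar\tau>0\}$. Since $Z=\{\tau_Z>0\}$, we have almost everywhere
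\[
\partial_r|\tau_Z-\bar\tau|\le\Bigl|\nabla\tau_Z+\frac rn\one_Z\nabla r\Bigr|-\frac rn\one_{Z\triangle B_a}.
\]
For $0<\eta<t$, \eqref{eq:torsion-gradient} gives $|\tau_Z-\bar\tau|\le Ct\eta$ in $B_\eta$. By Lemma~\ref{lem:ray} with inner radius $\eta$, and \eqref{eq:radial-torsion},
\[
\int_{B_L\setminus B_\eta}r\,\one_{Z\triangle B_a}\le C_L\,t\eta+C_{L,\eta}\,\eps+o(1).
\]
Now $Z\cap B_L=E_\sigma\cap B_L$. Taking first $\eta$ and then $\eps$ small proves \eqref{eq:round}. The same argument applies to the sets $F_\theta$.

\medskip
\noindent\textbf{Step 3:} The limit is a singular radial solution.

Let $f^*$ be the nonincreasing function of $r$ on $B_L$ which is equimeasurable with $f|_{B_L}$. The volume of $(E_\sigma\cap B_L)\triangle\{f^*>\sigma\}$ is at most twice the infimum in \eqref{eq:round}. We integrate in $\sigma$, using \eqref{eq:uniform} for large $\sigma$, and find that $\int_{B_L}|f-f^*|\to0$. The same holds for $g$. By Helly's theorem and a diagonal argument, there are nonincreasing functions $\bar f,\bar g$ on $(0,\infty)$ such that, along a subsequence,
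\[
\int_{B_L}\bigl(|f-\bar f(r)|+|g-\bar g(r)|\bigr)\to0\qquad\text{for every }L.
\]
By \eqref{eq:bounds} and \eqref{eq:uniform}, $\bar f$ and $\bar g$ are comparable to $r^{-\beta-2}$ and $r^{-\alpha-2}$.

Define $\mathbf b$ by $G(o,\cdot)=\mathbf b^{2-n}/((n-2)\omega)$. Colding and Minicozzi \cite{CM1,CM2} proved that, on a manifold with $\Ric\ge0$ and $\omega>0$, $\mathbf b/r\to1$ at infinity, and the mean of $\bigl||\nabla\mathbf b|^2-1\bigr|$ over $B_R$ tends to $0$ as $R\to\infty$. After rescaling, $\mathbf b-r\to0$ uniformly on $B_L$ and $|\nabla\mathbf b|^2\to1$ in $L^1(B_L)$. Since $\mathbf b^{2-n}$ is harmonic away from $o$, we have $\Delta\mathbf b=(n-1)|\nabla\mathbf b|^2/\mathbf b$. Therefore
\[
G\bigl(h(\mathbf b)|\nabla\mathbf b|^2\bigr)=(G_0h)(\mathbf b)\qquad\text{for }h\in C_c(0,\infty),
\]
as both sides have the same Laplacian and vanish at infinity. By density and the bound $\sup_y\int_{B_L}G(\cdot,y)\le CL^2$, it follows that
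\begin{equation}\label{eq:newton}
G(f\one_{B_t})-G_0(\bar f\one_{(0,t)})(r)\to0\quad\text{in }L^1(B_L)\qquad\text{for all }t,L>0,
\end{equation}
and likewise for $g$. Also $G(f\one_{M\setminus B_{2t}})\le Cv_t(o)\le Ct^{-\beta}$ in $B_t$, and similarly for $g$. Hence $u-U(r)\to0$ and $v-V(r)\to0$ in $L^1(B_L)$, where $U=G_0\bar g$ and $V=G_0\bar f$. It follows that $\bar f=U^q$ and $\bar g=V^p$ almost everywhere, so Lemma~\ref{lem:ode} applies to $(U,V)$.

\medskip
\noindent\textbf{Step 4:} The deficit vanishes.

Fix $0<T<1/4$ and let $S=\{|r-1|<T\}$. For each $j$, let $\Omega$ be given by Lemma~\ref{lem:domain}, so that $B_1\subset\Omega\subset B_{1+T/2}$. We pass to the limit in \eqref{eq:upper}.

The function $G(g\one_{M\setminus S})$ is harmonic in $S$ and is at most $u$. On $\{|r-1|\le3T/4\}$ it is at most $Cu_{T/4}\le C_T$, so its gradient there is at most $C_T$. Averaging over small balls centered on $\partial\Omega$, and using that $U$ is decreasing, we get $\limsup a\le U(1)$. Likewise $\limsup b\le V(1)$. Also $\limsup|\Omega|\le\omega(1+T)^n/n$.

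By \eqref{eq:mean} and Step~3, $u_T+v_T\le C$ in $S$ for large $j$, and $\int_S(f+g)\le CT+o(1)$, with $C$ independent of $T$. Since $\mu$ is finite, $\mu(S\times S)\to0$. By Lemma~\ref{lem:domain}, the last term in \eqref{eq:upper} is at most $CT+o(1)$.

For $r>1$ we have $G_0(\bar f\one_{(0,1)})(r)=-V'(1)r^{2-n}/(n-2)$. Truncating both factors and using \eqref{eq:newton}, we obtain
\[
\liminf\int_{M\setminus\Omega}g\,G(f\one_\Omega)\ge\liminf\int_{M\setminus B_{1+T}}g\,G(f\one_{B_1})\ge-\frac{\omega V'(1)}{n-2}\int_{1+T}^\infty s\,\bar g(s)\,ds .
\]
As $T\to0$, the last integral tends to $(n-2)U(1)+U'(1)$. The other cross term is symmetric.

In the original metric, $\Omega$ contains $B_{R_j}$. So \eqref{eq:fatou} and \eqref{eq:upper} give, on letting $T\to0$,
\[
\D_\infty\le\frac\omega n\Bigl[\frac{U^{q+1}}{q+1}+\frac{V^{p+1}}{p+1}
+\alpha V'\Bigl(U+\frac{U'}{n-2}\Bigr)+\beta U'\Bigl(V+\frac{V'}{n-2}\Bigr)\Bigr]_{r=1}=\frac\omega nP .
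\]
By Lemma~\ref{lem:ode}, $P\le0$. Thus $\D_\infty=0$ in all cases.

\medskip
\noindent\textbf{Step 5:} The manifold is Euclidean.

We return to the original metric. Since $e\equiv0$, equality holds in \eqref{eq:sign} on the ranges of $u$ and $v$. These ranges are intervals, so $f=c_1u^q$ and $g=c_2v^p$. After multiplication by constants, $(u,v)$ solves \eqref{eq:LE}, and in particular it is smooth.

Call $(\sigma,\theta)$ \emph{admissible} if $\sigma$ and $\theta$ are regular values of $f$ and $g$ and $D_0(E_\sigma,F_\theta)=0$. Almost every pair is admissible. For such a pair, $Z=E_\sigma\cap F_\theta$ satisfies an exterior ball condition at each boundary point, so $\tau_Z$ is continuous on $M$. We have $\delta_W=0$ and $\nabla\tau_Z=\nabla w_W$ in $Z$. By \eqref{eq:bochner} and the strong maximum principle,
\begin{equation}\label{eq:hessian}
\nabla^2w_W=-\tfrac1nI\qquad\text{on every component of $W$ which meets }Z .
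\end{equation}
In particular $\nabla^2\tau_Z=-\frac1nI$ in $Z$. Start at any point of $Z$ and follow the geodesic in the direction of $\nabla\tau_Z$. Along it $\nabla\tau_Z$ stays tangent and $\tau_Z$ increases, until we reach a critical point $x_0\in Z$. Put $a^2=2n\tau_Z(x_0)$. Along every unit speed geodesic from $x_0$, $\tau_Z=(a^2-t^2)/(2n)$ for $0\le t\le a$. Hence the component of $Z$ containing $x_0$ is $B_a(x_0)$, and $\Delta d(x_0,\cdot)^2=2n$ there. By the equality case of Bishop's theorem, this component is isometric to a Euclidean ball. Every closed ball of $M$ lies in such a component when $\sigma$ and $\theta$ are small. So all balls of $M$ have Euclidean volume, and $M$ is isometric to $\R^n$.

\medskip
\noindent\textbf{Step 6:} The solution is a ground state.

By \eqref{eq:hessian}, $w_W$ has at most one critical point in a component of $W$ which meets $Z$. So each component of $W$ contains at most one component of $Z$.

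Fix $\sigma$ such that $(\sigma,\theta)$ is admissible for almost every $\theta$, and let $x\in E_\sigma$. As $\theta\downarrow0$ through admissible values, the component of $W$ containing $x$ increases to $\R^n$. Hence the component of $Z$ containing $x$ increases to $E_\sigma$. This component is a ball, and its radius $a$ satisfies $a^2/(n(n-2))\le w_{E_\sigma}(x)<\infty$. Thus $E_\sigma$ is a ball. In the same way, $F_\theta$ is a ball or is empty for almost every $\theta$.

If $(\sigma,\theta)$ is admissible and one of the balls $E_\sigma,F_\theta$ contains the other, they are concentric, because $\nabla\tau_Z=\nabla w_W$ in $Z$. Taking $\theta$ small, we see that almost all the balls $E_\sigma$ have a common center. Taking $\sigma$ small, we see that almost all the balls $F_\theta$ have this center too. So $u$ and $v$ are radial about one point, say the origin, and decrease to $0$.

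The last argument is the usual radial comparison (see, e.g., \cite{GHPY}). After a dilation, $u(0)=U_0(0)$. If $v(0)>V_0(0)$, the radial equations show that $u-U_0$ is decreasing and $v-V_0$ is increasing on $(0,\infty)$. This is impossible, since $v-V_0\to0$. The case $v(0)<V_0(0)$ is symmetric. Hence $v(0)=V_0(0)$, and $(u,v)=(U_0,V_0)$ by uniqueness for the initial value problem.
\end{proof}

\begin{remark}[On the hypotheses]\label{rem:sharp}
Nonnegative scalar curvature is not enough for Theorem~\ref{thm:main}. Let $\mathcal G$ be the Green function of the conformal Laplacian of the round $\mathbb{RP}^n$, with pole $x_0$. Multiplying the metric by $\mathcal G^{4/(n-2)}$ makes $\mathbb{RP}^n\setminus\{x_0\}$ complete and scalar-flat. For a suitable $c>0$, the pair $u=v=c/\mathcal G$ solves \eqref{eq:LE} there with $p=q=(n+2)/(n-2)$.

The conclusion also fails in general above the hyperbola. For $n\ge4$, a ground state of $\R^{n-1}$ gives a positive solution on $\R^{n-1}\times\mathbb S^1$, with exponents that are supercritical in dimension $n$.
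\end{remark}

\end{document}
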